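\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fl}{\mathcal{B}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieb}{\mathfrak{b}}
\newcommand{\lien}{\mathfrak{n}}
\newcommand{\liet}{\mathfrak{t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

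\begin{document}

\title[Open orbits and dual Schubert varieties]{Open orbits, characteristic cycles and smoothness of Langlands dual Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x\le w$ be elements of the Weyl group of a complex semisimple group.
We prove that the conormal variety of the Schubert cell of $x$ has multiplicity one in the characteristic cycle of the cell of $w$
if and only if the opposite Schubert variety of $x$ for the Langlands dual group is smooth at $w$.
When the Schubert variety $X_w$ is smooth, this is also equivalent to the existence of an open Borel orbit in the conormal bundle of the cell of $x$ in $X_w$.
In type $A$ the last statement is a conjecture of Mellit. It contains the equivalence of the two geometric criteria of Lapid and M\'inguez for
$\square$-irreducibility of representations of $p$-adic general linear groups. The proof is geometric and is the same in all types.
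\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper explains a coincidence which came to light in the representation theory of $p$-adic groups, and extends it to all root systems.

An irreducible representation $\pi$ of $\GL_n$ over a non-archimedean local field is called $\square$-irreducible if the induced representation $\pi\times\pi$ is irreducible.
For $\pi$ with a regular multisegment, Lapid and M\'inguez \cite{LM18} found two geometric characterizations of this property.
The first asks for an open orbit in a component of a commuting variety. The second asks that a Schubert variety be smooth along a given cell.
They matched the two by reducing both to one list of forbidden patterns.
They noted the absence of a geometric reason, and raised the question of what happens outside type $A$.

To formulate the problem in general, let $G$ be a simply connected complex semisimple group with Borel subgroup $B$, Weyl group $W$ and flag variety $\Fl=G/B$.
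For $x\in W$ let $C_x=BxB/B$, let $X_x$ be its closure, and let $X^x=w_0X_{w_0x}$ be the opposite Schubert variety, where $w_0$ is the longest element.
We write $\check X^x$ for the opposite Schubert variety of $x$ in the flag variety of the Langlands dual group.
Elements of $W$ are identified with the torus-fixed points of either flag variety.

\begin{conjecture}[Mellit, see {\cite[\S6]{LM25}}] \label{conj: Mellit}
Let $G=\SL_n$ and $x\le w$. Assume that $X_w$ is smooth.
Then the conormal bundle of $C_x$ in $X_w$ has an open $B$-orbit if and only if $X^x$ is smooth at $w$.
\end{conjecture}

The equivalence obtained in \cite{LM18} corresponds to the case where $w$ avoids the pattern $231$.

We approach the conjecture through characteristic cycles.
Let $\Lambda_x\subset T^*\Fl$ be the closure of the conormal bundle of $C_x$.
Denote by $a(x,y)\ge0$ the multiplicity of $\Lambda_x$ in the characteristic cycle of the intersection complex $\IC(X_y)$.
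Denote by $m(x,w)$ its multiplicity in the characteristic cycle of the constant perverse sheaf on $C_w$, extended by zero.
In terms of Kazhdan--Lusztig polynomials,
\begin{equation} \label{eq: mKL}
m(x,w)=\sum_{x\le y\le w}P_{w_0w,w_0y}(1)\,a(x,y).
\end{equation}
Here $a(x,x)=1$, and all the coefficients $P_{w_0w,w_0y}(1)$ are positive.
Finally, let $\lieb_p$ be the Borel subalgebra corresponding to $p\in\Fl$, let $\lieb=\operatorname{Lie}B$, and set
\[
Z_w=\overline{\{(p,\xi)\in C_w\times\lieb:\xi\in\lieb_p\}}\subset\Fl\times\lieb.
\]
This variety contains $\Lambda_x$ for every $x\le w$.

\begin{theorem} \label{thm: main}
For any $G$ and any $x\le w$ the following conditions are equivalent.
\begin{enumerate}
\item \label{cond: smooth} $\check X^x$ is smooth at $w$.
\item \label{cond: mult} $m(x,w)=1$.
\item \label{cond: CC} $P_{w_0w,w_0x}=1$, and $a(x,y)=0$ for all $y$ such that $x<y\le w$.
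\item \label{cond: Z} $Z_w$ is smooth at the generic point of $\Lambda_x$.
\end{enumerate}
If $X_w$ is smooth, they are also equivalent to the following.
\begin{enumerate}
\setcounter{enumi}{4}
\item \label{cond: orbit} The conormal bundle of $C_x$ in $X_w$ has an open $B$-orbit.
\end{enumerate}
In particular, Conjecture \ref{conj: Mellit} is true.
\end{theorem}

The dual group is essential. With $X^x$ in place of $\check X^x$ the theorem fails for $\Sp_4$ (Example \ref{ex: Sp4}).

Taking $w=w_0$ we determine, in all types, the components of the Steinberg variety which contain an open $G$-orbit.
Let $\lien$ be the nilradical of $\lieb$.

\begin{corollary} \label{cor: Steinberg}
The group $B\cap xBx^{-1}$ has an open orbit in $\lien\cap\Ad(x)\lien$ if and only if $\check X^x$ is smooth.
\end{corollary}

The latter condition can be read off from patterns in root subsystems \cite{BP}.

The theorem also bears on the numbers $a(x,y)$.
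Kazhdan and Lusztig \cite{KL} expected that in type $A$ they vanish for $x<y$.
This holds for Grassmannians \cite{BFL}, but it is false in general \cite{KS}. For other types see \cite{KT, BF}.
It is obvious that $a(x,y)=0$ if $x<y$ and $X_y$ is smooth at $x$. Theorem \ref{thm: main} provides a second vanishing statement, in which
the smoothness is assumed at the other end of the Bruhat interval and on the dual side.
In the simply laced case, smoothness is the same as rational smoothness by a theorem of Peterson \cite{CK}, and we obtain the following.

\begin{corollary}
Let $G$ be simply laced and $x<w$. If $P_{w_0w,w_0x}=1$, then $\Lambda_x$ does not occur in the characteristic cycle of $\IC(X_w)$.
\end{corollary}

In the opposite direction, whenever $\check X^x$ is singular but rationally smooth at $w$, some $\IC(X_y)$ with $x<y\le w$ has a reducible characteristic cycle.

The implication \eqref{cond: smooth}$\implies$\eqref{cond: orbit} comes from a more precise result, Theorem \ref{thm: ring}.
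It identifies a completed local ring at the generic point of $\Lambda_x$ with the structure algebra of the Bruhat graph of $[x,w]$,
and it computes the codimension of a general orbit when $X_w$ is only assumed to be smooth along $C_x$.
As a by-product, the cohomology ring of every smooth Richardson variety of simply laced type is a complete intersection (Corollary \ref{cor: ci}).

The link between open orbits and $\square$-irreducibility has seen much recent progress.
Droschl \cite{Dr} proved that an open orbit implies $\square$-irreducibility, and Lapid and M\'inguez \cite{LM26} established the equivalence for multiplicity free multisegments.
See also \cite{La, LS} for the open orbit condition itself.
Our subject is the other link, to smoothness, and we do not use these results.
We do not obtain a substitute for the smoothness criterion for non-regular multisegments, nor a formula for $m(x,w)$ when it exceeds one.

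Here is the idea of the proof.
The variety $Z_y$ maps to the Cartan subalgebra $\liet$, and $m(x,y)$ is the multiplicity of $\Lambda_x$ in the fiber over $0$ \cite{Gi}.
Two kinds of functions on $Z_y$ have explicit divisors: the \emph{roots}, pulled back from $\liet$, and the Pl\"ucker coordinates,
whose orders of vanishing are given by \emph{coroots}.
Multiplicity one forces each Pl\"ucker coordinate of weight $y\lambda$ to be a unit times a product of roots, with coroots as exponents.
(This is reminiscent of the Horn uniformization of Kapranov \cite{Ka} and Huh \cite{Huh}.)
Comparing these products for adjacent elements of the Bruhat order leads to the congruences satisfied by the normal weights of a smooth subvariety of the dual flag variety.
Conversely, the congruences allow us to construct a unit on $Z_y$, and hence to pass from multiplicity one below $y$ to multiplicity one at $y$.
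For this we use the normality of $Z_y$, proved by Breuil, Hellmann and Schraen \cite{BHS} in their work on the trianguline variety.
The passage to open orbits uses zero schemes of vector fields, an idea which goes back to Akyildiz--Carrell \cite{AC} and Brion--Carrell \cite{BC} in the case $x=e$.

The divisors are computed in \S\ref{sec: deformation}.
In \S\ref{sec: smooth} we express the smoothness of $\check X^x$ by congruences, using Kumar's criterion.
The equivalence of the first four conditions of Theorem \ref{thm: main} is proved in \S\ref{sec: mult}.
Open orbits are treated in \S\ref{sec: orbits}, which ends with two examples.

\subsection*{Notation}
We write $B=TN$, $\liet=\operatorname{Lie}T$, $r=\dim\liet$ and $S=\C[\liet]$.
The Killing form $(\cdot,\cdot)$ identifies $\lieg$ with its dual.
Let $\Phi^+$ be the set of roots of $\lien$ and $\Phi^-=-\Phi^+$.
A root $\alpha$ has coroot $\alpha^\vee\in\liet$, reflection $s_\alpha$, root space $\lieg_\alpha$ and root subgroup $U_\alpha$.
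Weights are always integral. For $y\in W$ let
\[
I(y)=\{\alpha\in\Phi^+:s_\alpha y<y\}=\Phi^+\cap y\Phi^-.
\]
The element $x\in W$ is fixed throughout. For $y\ge x$ we split $I(y)$ into the two sets
\[
E(y)=\{\alpha\in I(y):s_\alpha y\ge x\},\qquad M(y)=\{\alpha\in\Phi^+:s_\alpha y\not\ge x\}.
\]
An \emph{edge} with \emph{label} $\alpha$ is a pair $(y,s_\alpha y)$ where $y\ge x$ and $\alpha\in E(y)$.
It is a \emph{cover} if $\ell(s_\alpha y)=\ell(y)-1$.
For a set $\Psi$ of roots and a weight $\mu$ we define a rational function on $\liet$ by
\[
\Pi_\Psi^\mu=\prod_{\beta\in\Psi}\beta^{\pair\mu{\beta^\vee}}.
\]
If $\pair\mu{\alpha^\vee}=0$, then it restricts to a non-zero rational function on the hyperplane $\Ker\alpha$.

\section{A deformation of the conormal variety} \label{sec: deformation}

\subsection{}
Let $Z\subset\Fl\times\lieb$ be the closed subscheme defined by $\xi\in\lieb_p$.
It is the inverse image of $\lieb$ in the Grothendieck--Springer resolution of $\lieg$.
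Reducing $\xi$ modulo the nilradicals of $\lieb$ and of $\lieb_p$ gives two maps
\[
\kappa,\kappa':Z\rightarrow\liet.
\]
Functions on $\liet$ are regarded as functions on $Z$ by means of $\kappa$.

For $p\in C_y$ the space $\lieb\cap\lieb_p$ has codimension $\ell(y)$ in $\lieb$ and maps onto $\liet$.
Hence the irreducible components of $Z$ are the varieties $Z_y$, $y\in W$, all of dimension $\dim\lieb$, and each fiber of $\kappa$ has dimension $\dim\lien$.
On $Z_y$ we have $\kappa'=y^{-1}\kappa$. The irreducible components of $\kappa^{-1}(0)$ are the varieties $\Lambda_y$.

Let $\eta$ be the generic point of $\Lambda_x$. We will use the following known facts.
They are stated in \cite{BHS} for the varieties $G\times^BZ_y$.

\begin{theorem} \label{thm: known}
Let $y\in W$.
\begin{enumerate}
\item \cite[Theorem 2.3.6]{BHS} The variety $Z_y$ is normal.
\item \cite{Gi}, \cite[\S2.4]{BHS} The multiplicity of $\Lambda_x$ in the scheme $Z_y\cap\kappa^{-1}(0)$ is $m(x,y)$.
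\end{enumerate}
\end{theorem}

The first part rests on the Cohen--Macaulay property of $Z_y$, due to Bezrukavnikov and Riche \cite{BR}.
By the second part and \eqref{eq: mKL}, we have $\eta\in Z_y$ if and only if $y\ge x$.
In this case the local ring $\OO_y$ of $Z_y$ at $\eta$ is a normal domain of dimension $r$, and
\begin{equation} \label{eq: length}
m(x,y)=\operatorname{length}\OO_y/\liet^*\OO_y.
\end{equation}
Thus $m(x,y)=1$ means that $\OO_y$ is regular and that a basis of $\liet^*$ is a regular system of parameters.
When this holds, non-proportional linear forms are non-associate prime elements of $\OO_y$.

\subsection{Divisors}
For $y\in W$ and $\alpha\in\Phi^+$ let $H_{y,\alpha}$ be the closure of
\[
\{(p,\xi)\in Z:p\in C_y,\ \alpha(\kappa(p,\xi))=0\}.
\]
It is a prime divisor of $Z_y$.

Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights.
For each $i$ let $p_{y,i}$ be the Pl\"ucker coordinate of extremal weight $y\varpi_i$.
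This is the function on $G/N$ which sends $g$ to the coefficient of a fixed vector of weight $y\varpi_i$ in $gv_i$, where $v_i$ is a highest weight vector of weight $\varpi_i$.
We also view it as a section of a line bundle on $\Fl$, and hence on $Z$. It has no zeros over $C_y$.
Given $y\ge x$ and a weight $\mu$, we define a rational function on $Z_y$ by
\[
f_y^\mu=\prod_i(p_{y,i}/p_{x,i})^{n_i},\qquad\text{where }-y^{-1}\mu=\sum_in_i\varpi_i.
\]

\begin{lemma} \label{lem: divisors}
Let $y\in W$ and $\alpha\in\Phi^+$, and put $y'=s_\alpha y$.
\begin{enumerate}
\item \label{part: root} The divisor of $\alpha$ on $Z_y$ is $H_{y,\alpha}$ if $y'>y$, and $H_{y,\alpha}+H_{y',\alpha}$ if $y'<y$.
\item \label{part: plucker} The divisor of $p_{y,i}$ on $Z_y$ is $-\sum_{\beta\in I(y)}\pair{y\varpi_i}{\beta^\vee}H_{s_\beta y,\beta}$.
\item \label{part: restrict} Suppose that $x\le y'<y$ and $\pair\mu{\alpha^\vee}=0$. Then $f_y^\mu$ and $f_{y'}^\mu$ restrict to non-zero rational functions on $H_{y',\alpha}$,
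and the two restrictions differ by a constant factor.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\liet_\alpha\subset\liet$ be the open set where no positive root other than $\alpha$ vanishes.
The complement of $\bigcup_\alpha\liet_\alpha$ has codimension at least two, and the same is true of its inverse image in $Z_y$.
It therefore suffices to describe $Z_y$ over each $\liet_\alpha$.

Let $N^\alpha$ be the product of the groups $U_\beta$, $\beta\in\Phi^+\setminus\{\alpha\}$, in a fixed order. The map
\[
N^\alpha\times(\liet_\alpha+\lieg_\alpha)\rightarrow\liet_\alpha+\lien,\qquad(n,\xi)\mapsto\Ad(n)\xi
\]
is an isomorphism. Indeed, in root coordinates ordered by height it is triangular over $\liet_\alpha$, with diagonal entries $-\beta(t)$ for $\beta\ne\alpha$ and $1$ for $\alpha$.
Let $L$ be the subgroup generated by $T$ and $U_{\pm\alpha}$.
For $\xi\in\liet_\alpha+\lieg_\alpha$ the semisimple part of $\xi$ is $U_\alpha$-conjugate to an element of $\liet_\alpha$, whose centralizer lies in $L$.
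Hence every $p$ with $\xi\in\lieb_p$ lies on one of the disjoint projective lines $LvB/B$, where $v\in W$ and $v<s_\alpha v$.

Consider such a line, with the affine coordinate $z$ given by $p=u_{-\alpha}(z)vB$.
The point $z=0$ lies in $C_v$ and all other points lie in $C_{s_\alpha v}$.
Write $\xi=t+ce_\alpha$ for a suitable root vector $e_\alpha$. A computation in $\SL_2$ shows that the condition $\xi\in\lieb_p$ reads
\[
z(\alpha(t)+cz)=0.
\]
Thus, by means of $(n,p,\xi)\mapsto(np,\Ad(n)\xi)$, the parts of $Z_v$ and of $Z_{s_\alpha v}$ over $\liet_\alpha$ are the products of $N^\alpha$ with the smooth varieties
\[
\{z=0\}\qquad\text{and}\qquad\{\alpha(t)+cz=0\}
\]
respectively. (Near $z=\infty$ the second equation is $\alpha(t)z^{-1}+c=0$.)
On the first variety $\alpha$ is a coordinate. On the second we have $\alpha=-cz$, where $c=0$ defines $H_{s_\alpha v,\alpha}$ and $z=0$ defines $H_{v,\alpha}$.
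This proves part \ref{part: root}.

Now suppose that $y'<y$, take $v=y'$, and put $k=\pair{y'\varpi_i}{\alpha^\vee}=-\pair{y\varpi_i}{\alpha^\vee}\ge0$.
The vector $u_{-\alpha}(z)y'v_i$ is a sum of non-zero terms of weights $y'\varpi_i-j\alpha$, $0\le j\le k$, and the $j$-th term is proportional to $z^j$.
The last one has weight $y\varpi_i$. Since $n-1$ raises weights for $n\in N^\alpha$, we get
\begin{equation} \label{eq: chart}
p_{y,i}/p_{y',i}=c_iz^k(1+O(z))
\end{equation}
with a non-zero constant $c_i$. Over $\liet_\alpha$, the part of $Z_y$ which is not above $C_y$ is $\{z=0\}$ if $y'<y$, and is empty otherwise.
This proves part \ref{part: plucker}.

In part \ref{part: restrict} we have $y^{-1}\mu=y'^{-1}\mu$, so the same exponents $n_i$ occur in $f_y^\mu$ and $f_{y'}^\mu$.
Multiplying the $n_i$-th powers of \eqref{eq: chart} gives a constant times $1+O(z)$.
Finally, $H_{y',\alpha}$ dominates $X_{y'}$, on which neither $p_{x,i}$ nor $p_{y',i}$ vanishes identically.
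\end{proof}

\section{Smooth points of the dual Schubert variety} \label{sec: smooth}

\subsection{} \label{sec: curves}
We recall a few standard facts, valid for any flag variety.
The weights of the tangent space at $y$ are the elements of $y\Phi^-$.
The $T$-stable curves through $y$ join it to the points $s_\beta y$, $\beta\in\Phi^+$.
Such a curve lies in a Schubert variety, or in an opposite one, exactly when both of its fixed points do.
If a closed $T$-stable subvariety $Y$ is smooth at $y$, then $T_yY$ is spanned by the tangent lines of the $T$-stable curves contained in $Y$.
(Consider the fixed loci of the subtori $(\Ker\beta)^\circ$.)
In particular, if $\check X^x$ is smooth at $y$, then its normal weights at $y$ are the $\beta^\vee$ with $\beta\in M(y)$.

Let $\sigma(y)\in\operatorname{Sym}\liet$ be the restriction to $y$ of the equivariant class of $\check X^x$.
It is homogeneous of degree $\ell(x)$, it vanishes unless $y\ge x$, and
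\begin{equation} \label{eq: GKM}
\sigma(y)\equiv\sigma(s_\beta y)\pmod{\beta^\vee}
\end{equation}
for all $y$ and $\beta$. For $y\ge x$, Kumar's criterion \cite{Ku} (see also \cite[Chapter 7]{BL}) asserts that
\begin{equation} \label{eq: Kumar}
\check X^x\text{ is smooth at }y\iff\sigma(y)=\prod_{\beta\in M(y)}\beta^\vee.
\end{equation}

\begin{definition}
An edge $(y,y')$ with label $\alpha$ is \emph{congruent} if the coroots of $M(y)$ and the coroots of $M(y')$ give the same multiset in $\liet/\C\alpha^\vee$.
\end{definition}

\begin{proposition} \label{prop: congruent}
Let $w\ge x$. If $\check X^x$ is smooth at $w$, then every edge $(y,y')$ with $y\le w$ is congruent.
Conversely, if $w$ is joined to $x$ by a descending chain of congruent covers, then $\check X^x$ is smooth at $w$.
\end{proposition}

\begin{proof}
The singular locus of $\check X^x$ is a union of opposite Schubert varieties.
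If it misses $w$, then it misses the opposite cells of all elements of $[x,w]$, and hence the curve joining $y$ and $y'$.
The torus $(\Ker\alpha^\vee)^\circ$ fixes this curve pointwise, so it has the same weights on all fibers of the normal bundle along the curve.
This is the first assertion.

For the second it suffices to show that smoothness passes from $y'$ to $y$ along a congruent edge.
By \eqref{eq: Kumar} for $y'$ we have $\#M(y)=\#M(y')=\ell(x)$.
By \eqref{eq: GKM}, $\sigma(y)$ is divisible by $\beta^\vee$ for each $\beta\in M(y)$.
Comparing degrees, $\sigma(y)=c\prod_{\beta\in M(y)}\beta^\vee$ for a constant $c$.
Modulo $\alpha^\vee$ the product is non-zero and equal to $\sigma(y')$. Hence $c=1$ by \eqref{eq: GKM}, and \eqref{eq: Kumar} applies.
\end{proof}

\subsection{}
The geometry of $Z$ will produce the congruences in a multiplicative form.

\begin{proposition} \label{prop: product}
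For an edge $(y,y')$ with label $\alpha$ consider the following condition:
\begin{equation} \label{eq: star}
\Pi_{M(y')}^\mu/\Pi_{M(y)}^\mu\text{ is constant on $\Ker\alpha$ for every weight $\mu$ with $\pair\mu{\alpha^\vee}=0$.}
\end{equation}
Every congruent edge satisfies \eqref{eq: star}. Every cover which satisfies \eqref{eq: star} is congruent.
\end{proposition}

\begin{proof}
If $\beta^\vee\equiv\gamma^\vee$ modulo $\alpha^\vee$, then $\pair\mu{\beta^\vee}=\pair\mu{\gamma^\vee}$, and the restrictions of $\beta$ and $\gamma$ to $\Ker\alpha$ are proportional.
This gives the first assertion.

Assume that $(y,y')$ is a cover which satisfies \eqref{eq: star}.
Two positive roots other than $\alpha$ have proportional restrictions to $\Ker\alpha$ precisely when they span the same plane together with $\alpha$.
Fix such a plane $P$. By unique factorization, \eqref{eq: star} implies that
\begin{equation} \label{eq: sums}
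\sum_{\beta\in M(y)\cap P}\beta^\vee\equiv\sum_{\beta\in M(y')\cap P}\beta^\vee\pmod{\C\alpha^\vee}.
\end{equation}
We must show that the terms of the two sums can be matched modulo $\alpha^\vee$.

Let $W_P$ be the dihedral group generated by the reflections in the roots of $P$.
The map $v\mapsto v\Phi^+\cap P$ is an equivariant bijection from $W_Py$ to the set of positive systems of roots in $P$.
Number the positive systems cyclically, with $\Phi^+\cap P$ in position $0$, using integers of least absolute value.
If $v$ has position $j$, then $\#(I(v)\cap P)=|j|$.
Two elements whose values of $|j|$ differ by one are related by a reflection.
It follows that $v<v'$ in $W$ whenever the position of $v$ has smaller absolute value than that of $v'$.
Consequently the set $J$ of positions of the elements $v\not\ge x$ is either empty or an interval $[-a,b]$ with $a,b\ge0$ and $|a-b|\le1$.

Orient the numbering so that $y$ has position $k>0$.
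Then $I(y)\cap P=\{\gamma_1,\dots,\gamma_k\}$, where $s_{\gamma_i}$ acts on positions by $j\mapsto 2i-1-j$.
The element $s_{\gamma_i}y$ has position $j_i=2i-1-k$, so that
\[
M(y)\cap P=\{\gamma_i\ne\alpha:j_i\in J\}.
\]
As $y$ covers $y'$, the position of $y'$ is $\pm(k-1)$. In other words, $\alpha=\gamma_k$ or $\alpha=\gamma_1$.

If $\alpha=\gamma_k$, then $I(y')\cap P=\{\gamma_1,\dots,\gamma_{k-1}\}$ and $s_{\gamma_i}y'$ has position $j_i+1$. We set
\[
M'=M(y')\cap P=\{\gamma_i\ne\alpha:j_i\in J-1\}.
\]
If $\alpha=\gamma_1$, then $I(y')\cap P=s_\alpha\{\gamma_2,\dots,\gamma_k\}$ and $s_{s_\alpha\gamma_i}y'=s_\alpha s_{\gamma_i}y$ has position $1-j_i$. We set
\[
M'=s_\alpha(M(y')\cap P)=\{\gamma_i\ne\alpha:j_i\in 1-J\}.
\]
If $J$ is non-empty, then $1-J$ is the translate of $J$ by $1+a-b\in\{0,1,2\}$.

In both cases the coroots of $M'$ agree with those of $M(y')\cap P$ modulo $\alpha^\vee$.
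Moreover, the $j_i$ are distinct and have the same parity, and $J$ has been translated by at most $2$.
Hence each of the sets $M'$ and $M(y)\cap P$ has at most one element outside the other.
Cancel the common terms in \eqref{eq: sums}. Since no term is zero modulo $\alpha^\vee$, either nothing remains,
or one term remains on each side and these two are congruent.
\end{proof}

\section{Multiplicity one} \label{sec: mult}

In this section we prove that conditions \eqref{cond: smooth}--\eqref{cond: Z} of Theorem \ref{thm: main} are equivalent.
The equivalence of \eqref{cond: mult} and \eqref{cond: CC} is immediate from \eqref{eq: mKL}.

\subsection{}
Let $y\ge x$, $\alpha\in I(y)$ and $y'=s_\alpha y$. By Lemma \ref{lem: divisors}, $H_{y',\alpha}$ is the whole zero locus of $\alpha$ on $Z_{y'}$.
Thus it contains $\eta$ if and only if $\alpha\in E(y)$.

\begin{lemma} \label{lem: mono}
Let $(y,y')$ be an edge with label $\alpha$.
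\begin{enumerate}
\item The local ring of $H_{y',\alpha}$ at $\eta$ is $\OO_{y'}/\alpha$. It is a quotient of $\OO_y/\alpha$, and therefore $m(x,y')\le m(x,y)$.
\item If $\eta\notin H_{y,\alpha}$, then $\OO_y/\alpha=\OO_{y'}/\alpha$ and $m(x,y)=m(x,y')$.
\item If $m(x,y)=1$, then $\eta\notin H_{y,\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a Noetherian normal domain, an element whose divisor is a prime divisor generates the corresponding prime ideal.
The first two parts therefore follow from Lemma \ref{lem: divisors} part \ref{part: root} and \eqref{eq: length}.
In the third, $\alpha$ is prime in $\OO_y$, so only one component of its divisor contains $\eta$.
\end{proof}

For $y\ge x$ and a weight $\mu$ define a rational function on $Z_y$ by
\[
h_y^\mu=\Pi_{E(y)}^\mu/f_y^\mu.
\]
The sections $p_{x,i}$ do not vanish at $\eta$. By Lemma \ref{lem: divisors}, the divisor of $f_y^\mu$ near $\eta$ is therefore
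$\sum_{\beta\in E(y)}\pair\mu{\beta^\vee}H_{s_\beta y,\beta}$, and hence
\begin{equation} \label{eq: divh}
\dv h_y^\mu=\sum_{\beta\in E(y)}\pair\mu{\beta^\vee}H_{y,\beta}\qquad\text{near }\eta.
\end{equation}
Together with Lemma \ref{lem: mono} this shows that
\begin{equation} \label{eq: unit}
\text{if $m(x,y)=1$, then $h_y^\mu$ is a unit of $\OO_y$ for every $\mu$.}
\end{equation}

\begin{lemma} \label{lem: restrict}
Let $(y,y')$ be an edge with label $\alpha$ and let $\pair\mu{\alpha^\vee}=0$. Then for some constant $c\ne0$ we have
\[
h_y^\mu=c\,\frac{\Pi_{M(y')}^\mu}{\Pi_{M(y)}^\mu}\,h_{y'}^\mu\qquad\text{on }H_{y',\alpha}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem: divisors} part \ref{part: restrict}, it suffices to show that $\Pi_{I(y)}^\mu/\Pi_{I(y')}^\mu$ is constant on $\Ker\alpha$.
The set $y\Phi^-$ consists of $I(y)$ and the negatives of the remaining positive roots. Hence
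\[
\Pi_{y\Phi^-}^\mu=\pm(\Pi_{I(y)}^\mu)^2/\Pi_{\Phi^+}^\mu,
\]
and likewise for $y'$. Now $y'\Phi^-=s_\alpha(y\Phi^-)$, and $s_\alpha$ fixes $\mu$ and acts trivially on $\Ker\alpha$.
Thus $\Pi_{y\Phi^-}^\mu$ and $\Pi_{y'\Phi^-}^\mu$ agree on $\Ker\alpha$. The square of the ratio in question is therefore $\pm1$.
\end{proof}

\subsection{}
We can now compare the multiplicity with the dual Schubert variety.

\begin{proof}[Proof of the implication \eqref{cond: smooth}$\implies$\eqref{cond: mult} of Theorem \ref{thm: main}]
We show by induction on $\ell(y)$ that $m(x,y)=1$ for all $y\in[x,w]$. This is clear for $y=x$.
If $y$ covers $x$, then $X_y$ is smooth along $C_x$ because it is normal. Hence $a(x,y)=0$, and $m(x,y)=1$ by \eqref{eq: mKL}.

Suppose that $\ell(y)-\ell(x)\ge2$. Then $y$ covers at least two elements of $[x,y]$, so $\#E(y)\ge2$.
The coroots of $E(y)$ are positive, so they generate a pointed cone.
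Choose $\alpha\in E(y)$ whose coroot spans an extremal ray, and a weight $\mu$ such that
\[
\pair\mu{\alpha^\vee}=0,\qquad\pair\mu{\beta^\vee}>0\ \text{ for all }\beta\in E(y)\setminus\{\alpha\}.
\]
By \eqref{eq: divh} and normality, $h_y^\mu\in\OO_y$.

Put $y'=s_\alpha y$. The edge $(y,y')$ satisfies \eqref{eq: star}, by Propositions \ref{prop: congruent} and \ref{prop: product}.
By Lemma \ref{lem: restrict}, the image of $h_y^\mu$ in the quotient $\OO_{y'}/\alpha$ of $\OO_y$ is a non-zero constant times the image of $h_{y'}^\mu$.
The latter is a unit by the induction hypothesis and \eqref{eq: unit}. Since $\OO_y$ is local, $h_y^\mu$ is a unit of $\OO_y$.

Take any $\beta\in E(y)\setminus\{\alpha\}$. By \eqref{eq: divh} we have $\eta\notin H_{y,\beta}$.
Lemma \ref{lem: mono} and the induction hypothesis give $m(x,y)=m(x,s_\beta y)=1$.
\end{proof}

\begin{proof}[Proof of the implication \eqref{cond: mult}$\implies$\eqref{cond: smooth} of Theorem \ref{thm: main}]
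By Lemma \ref{lem: mono} we have $m(x,y)=1$ for all $y\in[x,w]$.
Let $(y,y')$ be a cover with $y\le w$ and label $\alpha$, and let $\pair\mu{\alpha^\vee}=0$.
By \eqref{eq: unit} and Lemma \ref{lem: restrict}, the function $\Pi_{M(y')}^\mu/\Pi_{M(y)}^\mu$ is a unit of $\OO_{y'}/\alpha$.
This is a regular local ring, for which a basis of $(\Ker\alpha)^*$ is a regular system of parameters.
A product of powers of linear forms can be a unit in it only if it is constant.
Hence \eqref{eq: star} holds, and the cover is congruent by Proposition \ref{prop: product}.
We conclude by Proposition \ref{prop: congruent}.
\end{proof}

\subsection{}
Condition \eqref{cond: mult} implies condition \eqref{cond: Z} by \eqref{eq: length}. For the converse we use the symplectic form.

\begin{proof}[Proof of the implication \eqref{cond: Z}$\implies$\eqref{cond: mult} of Theorem \ref{thm: main}]
Assume that $\OO_w$ is regular. For $\alpha\in E(w)$ choose a local equation $z_\alpha\in\OO_w$ of $H_{s_\alpha w,\alpha}$ and write $\alpha=c_\alpha z_\alpha$ with $c_\alpha\in\OO_w$.

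Pulling back $Z_w$ and $\Lambda_x$ along $G/N\rightarrow\Fl$ gives subvarieties $\tilde Z\supset\tilde\Lambda$ of
\[
T^*(G/N)=\{(gN,\xi):\xi\in\Ad(g)\lieb\}.
\]
Here $\tilde\Lambda$ is the conormal variety of $BxB/N$, so it is Lagrangian. We work near a general point $q$ of $\tilde\Lambda$.
The Liouville form is $\theta=(\xi,dg\,g^{-1})$. Writing $g=nwt$ with $n\in N$ and $t\in T$, we see that on $\tilde Z$
\[
\theta=\sum_i(\kappa',\alpha_i^\vee)\,d\log p_{w,i},
\]
where the $\alpha_i$ are the simple roots. By Lemma \ref{lem: divisors} we have $p_{w,i}=u_i\prod_{\alpha\in E(w)}z_\alpha^{-\pair{w\varpi_i}{\alpha^\vee}}$ with $u_i$ invertible.
As $\kappa'=w^{-1}\kappa$, it follows that
\[
\theta=\sum_i(\kappa',\alpha_i^\vee)\,d\log u_i-\sum_{\alpha\in E(w)}(\kappa,\alpha^\vee)\,d\log z_\alpha.
\]
The function $(\kappa,\alpha^\vee)$ is a constant multiple of $c_\alpha z_\alpha$. Thus on $\tilde Z$ the form $d\theta$ is a linear combination of the forms
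$d(\kappa',\alpha_i^\vee)\wedge d\log u_i$ and $dc_\alpha\wedge dz_\alpha$.

Let $v\in T_q\tilde Z$ with $d\kappa(v)=0$, and let $v'\in T_q\tilde\Lambda$. The forms of the first kind vanish on $(v,v')$.
If $c_\alpha$ is a unit, then $dz_\alpha$ is proportional to $d\alpha$ at $q$ and kills both vectors.
Otherwise $c_\alpha$ and $z_\alpha$ both vanish on $\tilde\Lambda$, and their differentials kill $v'$.
Hence $d\theta(v,v')=0$ for all $v'$, which means that $v\in T_q\tilde\Lambda$.
So the scheme $Z_w\cap\kappa^{-1}(0)$ is generically reduced along $\Lambda_x$, as required.
\end{proof}

\section{Open orbits} \label{sec: orbits}

\subsection{}
In this section $w\ge x$ is fixed, and we assume that $X_w$ is smooth along $C_x$.
Let $d(x,w)$ be the codimension of a general $B$-orbit in the conormal bundle of $C_x$ in $X_w$.
Let $A$ be the local ring at $\eta$ of the scheme $Z\times_\Fl X_w$.
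We write $(\kappa,\kappa')$ for the ideal generated by the coordinates of $\kappa$ and $\kappa'$.

\begin{lemma} \label{lem: A}
The ring $A$ is a reduced complete intersection of dimension $r$. In particular, it embeds in $\prod_{y\in[x,w]}\OO_y$.
The embedding dimension of the Artinian ring $A/(\kappa,\kappa')$ is $d(x,w)$.
\end{lemma}

\begin{proof}
Let $Y$ be the smooth locus of $X_w$. The scheme $Z$ is the zero scheme of the vector field on $\Fl$ defined by $\xi\in\lieb$.
This vector field is tangent to $Y$. Hence $Z\times_\Fl Y$ is the zero scheme of a section of a vector bundle of rank $\ell(w)$ on $Y\times\lieb$.
Its components are open in the varieties $Z_y$, $y\le w$, so it has codimension $\ell(w)$ and is a local complete intersection.
It is generically reduced because $Z$ is \'etale over the regular semisimple part of $\lieb$. Therefore it is reduced.

Let $\nu:T^*Y\rightarrow\lieb^*$ be the moment map.
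The subscheme $\kappa=\kappa'=0$ of $Z\times_\Fl Y$ is defined in $T^*\Fl|_Y$ by the condition $\xi\in\lien=\lieb^\perp$.
It is thus the inverse image of the scheme $\nu^{-1}(0)$ under the smooth map $T^*\Fl|_Y\rightarrow T^*Y$.
The conormal bundle of $C_x$ in $Y$ is dense in a component of $\nu^{-1}(0)$, of dimension $\ell(w)$.
At a point $q$ of it, the tangent space of $\nu^{-1}(0)$ is the symplectic orthogonal of $T_q(Bq)$.
For general $q$ it has dimension $\ell(w)+d(x,w)$. In characteristic zero, the excess of this dimension over $\ell(w)$ is the embedding dimension at the generic point.
\end{proof}

Let $\mathcal H$ be the structure algebra of the Bruhat graph of $[x,w]$:
\[
\mathcal H=\{(a_y)\in S^{[x,w]}:a_y\equiv a_{s_\alpha y}\pmod\alpha\text{ whenever }y,s_\alpha y\in[x,w]\}.
\]
It is a finite graded $S$-algebra. Each $\lambda\in\liet^*$ gives two elements $(\lambda)_y$ and $(y\lambda)_y$ of $\mathcal H$.
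Let $\mathcal H_0$ be the subalgebra and $\mathcal J$ the ideal generated by all these elements.

\begin{theorem} \label{thm: ring}
Assume that $X_w$ is smooth along $C_x$ and that $\check X^x$ is smooth at $w$.
Let $K\supset\C$ be a coefficient field of the completion $\hat A$, and let $\hat S=K[[\liet]]$. Then
\[
\hat A\simeq\hat S\otimes_S\mathcal H,
\]
with $\lambda\circ\kappa$ and $\lambda\circ\kappa'$ corresponding to $(\lambda)_y$ and $(y\lambda)_y$.
Hence $d(x,w)$ is the embedding dimension of $\mathcal H/\mathcal J$.
\end{theorem}

\begin{proof}
By \S\ref{sec: mult} we have $m(x,y)=1$ for all $y\in[x,w]$.
Therefore each composition $\hat S\rightarrow\hat A\rightarrow\hat\OO_y$ is an isomorphism, and Lemma \ref{lem: A} embeds $\hat A$ in $\hat S^{[x,w]}$.
For an edge $(y,y')$ with $y\le w$ and label $\alpha$, the rings $\OO_y/\alpha$ and $\OO_{y'}/\alpha$ are the same quotient of $A$, by Lemma \ref{lem: mono}.
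As $\hat S$ is flat over $S$, we obtain
\[
\hat S\otimes_S\mathcal H_0\subset\hat A\subset\hat S\otimes_S\mathcal H.
\]
We claim that the outer terms agree after localization at any prime $\mathfrak p$ of $\hat S$ of height one.
The ring $\mathcal H_0$ is the coordinate ring of the union of the graphs $\{(t,y^{-1}t)\}$, $y\in[x,w]$.
The intersection of the graphs of $y$ and $v$ is defined in either of them by the linear forms $y\lambda-v\lambda$.
For $v\ne y$ these forms all lie in $\mathfrak p$ only if $vy^{-1}$ is a reflection $s_\alpha$ and $\mathfrak p=(\alpha)$, and in that case they generate $(\alpha)$.
The claim follows from the Chinese remainder theorem.

Now $\hat A$ is Cohen--Macaulay of dimension $r$ and finite over $\hat S$, so it is free over $\hat S$.
It is therefore the intersection of its localizations at the primes of height one.
Since $\hat S\otimes_S\mathcal H$ is torsion free, it coincides with $\hat A$. The last assertion follows from Lemma \ref{lem: A}.
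\end{proof}

\subsection{}
The smoothness of the whole of $X_w$ is needed only for the next lemma.

\begin{lemma} \label{lem: generated}
If $X_w$ is smooth, then $\mathcal H=\mathcal H_0$. Moreover, $\mathcal H$ has an $S$-basis indexed by $y\in[x,w]$, with degrees $\ell(w)-\ell(y)$.
\end{lemma}

\begin{proof}
For $y\in[x,w]$ let $b_y\in S^{[x,w]}$ be the tuple of restrictions to fixed points of the class of $X_y$ in $H_T^*(X_w)$.
The restriction map $H_T^*(\Fl)\rightarrow H_T^*(X_w)$ is onto, and $H_T^*(\Fl)$ is generated over $S$ by the Chern classes of line bundles.
Hence $b_y\in\mathcal H_0$.
The tuple $b_y$ is supported on $[x,y]$. By \S\ref{sec: curves}, its entry at $y$ is, up to sign, the product of the positive roots $\alpha$ with $y<s_\alpha y\le w$.

Let $0\ne a\in\mathcal H$ and let $y$ be maximal in its support. The congruences show that $a_y$ is divisible by this product.
Subtracting a multiple of $b_y$ and continuing downwards, we express $a$ as a combination of the $b_y$'s. These are linearly independent by triangularity.
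\end{proof}

\begin{proof}[End of proof of Theorem \ref{thm: main}]
Assume that $X_w$ is smooth. If \eqref{cond: smooth} holds, then $\mathcal H/\mathcal J=\C$ by Lemma \ref{lem: generated}, and $d(x,w)=0$ by Theorem \ref{thm: ring}.
This is condition \eqref{cond: orbit}.

Conversely, if $d(x,w)=0$, then $(\kappa,\kappa')$ is the maximal ideal of $A$ by Lemma \ref{lem: A}.
In the quotient $\OO_w$ we have $\kappa'=w^{-1}\kappa$. Hence $\liet^*$ generates the maximal ideal of $\OO_w$, and $m(x,w)=1$.
\end{proof}

\begin{corollary} \label{cor: ci}
Let $x\le w$.
\begin{enumerate}
\item If $G$ is simply laced and the Richardson variety $R=X_w\cap X^x$ is smooth, then $H^*(R,\C)$ is a complete intersection.
\item For any $G$, if $X_w$ is smooth and $\check X^x$ is smooth at $w$, then there are integers $e_1,\dots,e_r\ge0$ such that
\[
\sum_{y\in[x,w]}q^{\ell(w)-\ell(y)}=\prod_{i=1}^r(1+q+\dots+q^{e_i}).
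\]
\end{enumerate}
\end{corollary}

\begin{proof}
Near $x$ the variety $X_w$ is the product of $R$ and an affine space, and the same is true of $X^x$ near $w$.
So the hypotheses of Theorem \ref{thm: ring} hold in both parts.
By that theorem and Lemma \ref{lem: A}, $\mathcal H/\liet^*\mathcal H$ is a complete intersection.
In the first part this ring is $H^*(R,\C)$, by \cite{GKM}.
In the second, Lemma \ref{lem: generated} shows that it is generated by $r$ elements of degree one, and that its Hilbert series is the left-hand side.
\end{proof}

For $x=e$ the second part is the known factorization of the Poincar\'e polynomial of a smooth Schubert variety \cite{AC}.

\subsection{Some examples}

\begin{example} \label{ex: Sp4}
Let $G=\Sp_4$, let $x$ be the reflection in the short simple root, and let $w=w_0$.
The space $\lien\cap\Ad(x)\lien$ is the nilradical of the Siegel parabolic subalgebra. It is abelian of dimension $3$,
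so $B\cap xBx^{-1}$ acts on it through the two-dimensional torus $T$, and there is no open orbit.
Nevertheless $X^x$ is smooth, being the inverse image of a plane in $\mathbb P^3$.
In agreement with Corollary \ref{cor: Steinberg}, $\check X^x$ is singular: it is the inverse image of a tangent hyperplane section of the three-dimensional quadric.
\end{example}

\begin{example}
In condition \eqref{cond: orbit} it is not enough that $X_w$ be smooth along $C_x$.
Let $G=\SL_4$, $x=1324$ and $w=4231$. The singular locus of $X_w$ is $X_{2143}$, and $w_0x=w$.
Hence $X_w$ is smooth along $C_x$ and $X^x$ is smooth at $w$, so that $m(x,w)=1$.
The conormal space at $x$ has coordinates $\xi_{12},\xi_{13},\xi_{24},\xi_{34}$, and the stabilizer of $x$ acts on it through $T$.
The field of rational invariants is generated by $\xi_{12}\xi_{24}/\xi_{13}\xi_{34}$. Thus $d(x,w)=1$ and there is no open orbit.
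In terms of Theorem \ref{thm: ring}, the second Betti number of $X_w\cap X^x$ is $4$, whereas that of $\Fl$ is $3$.
\end{example}

\begin{thebibliography}{GKM}

\bibitem[AC]{AC} E. Akyildiz and J. B. Carrell, \emph{A generalization of the Kostant--Macdonald identity}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989).

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[BL]{BL} S. Billey and V. Lakshmibai, \emph{Singular loci of Schubert varieties}, Progress in Mathematics, vol. 182, Birkh\"auser, 2000.

\bibitem[BP]{BP} S. Billey and A. Postnikov, \emph{Smoothness of Schubert varieties via patterns in root subsystems}, Adv. in Appl. Math. \textbf{34} (2005).

\bibitem[BF]{BF} B. Boe and J. Fu, \emph{Characteristic cycles in Hermitian symmetric spaces}, Canad. J. Math. \textbf{49} (1997).

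\bibitem[BFL]{BFL} P. Bressler, M. Finkelberg and V. Lunts, \emph{Vanishing cycles on Grassmannians}, Duke Math. J. \textbf{61} (1990).

\bibitem[BHS]{BHS} C. Breuil, E. Hellmann and B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{130} (2019).

\bibitem[BC]{BC} M. Brion and J. B. Carrell, \emph{The equivariant cohomology ring of regular varieties}, Michigan Math. J. \textbf{52} (2004).

\bibitem[CK]{CK} J. B. Carrell and J. Kuttler, \emph{Smooth points of $T$-stable varieties in $G/B$ and the Peterson map}, Invent. Math. \textbf{151} (2003).

\bibitem[Dr]{Dr} J. Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.

\bibitem[Gi]{Gi} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. \textbf{84} (1986).

\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. \textbf{131} (1998).

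\bibitem[Huh]{Huh} J. Huh, \emph{Varieties with maximum likelihood degree one}, J. Algebr. Stat. \textbf{5} (2014).

\bibitem[Ka]{Ka} M. Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. \textbf{290} (1991).

\bibitem[KS]{KS} M. Kashiwara and Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. \textbf{89} (1997).

\bibitem[KT]{KT} M. Kashiwara and T. Tanisaki, \emph{The characteristic cycles of holonomic systems on a flag manifold related to the Weyl group algebra}, Invent. Math. \textbf{77} (1984).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{A topological approach to Springer's representations}, Adv. Math. \textbf{38} (1980).

\bibitem[Ku]{Ku} S. Kumar, \emph{The nil Hecke ring and singularity of Schubert varieties}, Invent. Math. \textbf{123} (1996).

\bibitem[La]{La} E. Lapid, \emph{A greedy open-orbit criterion for solvable algebraic group actions, with applications to Lusztig's nilpotent varieties}, arXiv:2608.14413.

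\bibitem[LM18]{LM18} E. Lapid and A. M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. \textbf{339} (2018); arXiv:1605.08545.

\bibitem[LM25]{LM25} E. Lapid and A. M\'inguez, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties II: applications and conjectures for representations of $\GL_n$ over a non-archimedean local field}, Pure Appl. Math. Q. \textbf{21} (2025); arXiv:2111.05162.

\bibitem[LM26]{LM26} E. Lapid and A. M\'inguez, \emph{Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type $A$}, arXiv:2610.26764.

\bibitem[LS]{LS} E. Lapid and M. Shusterman, \emph{A hereditary theorem for rigid and pseudorigid components of Lusztig's nilpotent varieties in type $A$}, arXiv:2609.06601.

\end{thebibliography}

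\end{document}
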